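\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amssymb,array}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{propABC}{Proposition}
\renewcommand{\thepropABC}{\Alph{propABC}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ps}{p_{\mathsf S}}
\newcommand{\ly}{\langle y\rangle}
\newcommand{\lx}{\langle x\rangle}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The Lane--Emden equation in a half-space]{Positive solutions to the Lane--Emden equation in the four-dimensional half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the Dirichlet problem
\[
-\Delta u=u^p\ \text{ in }\R^n_+,\qquad u=0\ \text{ on }\partial\R^n_+ .
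\]
Gidas and Spruck proved that it has no positive solution when $p>1$ is at most the Sobolev exponent. Whether this remains true for all $p>1$, with no assumption on the solution, is a long-standing question. We answer it negatively, already in dimension four. There is $p_0<5$ such that a positive classical solution exists for every $p\in(p_0,5)$ and every $n\geqslant4$.
\end{abstract}

\maketitle

\section{Introduction}

We study classical solutions $u\in C^2(\R^n_+)\cap C(\overline{\R^n_+})$ of
\begin{equation}\label{main}
-\Delta u=u^p,\quad u>0\ \text{ in }\R^n_+=\{x_n>0\},\qquad u=0\ \text{ on }\partial\R^n_+,
\end{equation}
where $n\geqslant2$ and $p>1$. This is the limit problem that appears when solutions of a superlinear Dirichlet problem are rescaled near the boundary. Liouville-type theorems for \eqref{main} have therefore been a basic source of \textit{a priori} estimates since the work of Gidas and Spruck \cite{GS81}.

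In the whole space, positive solutions exist as soon as $p$ reaches the Sobolev exponent. For \eqref{main}, on the contrary, non-existence has been proved for all $p>1$ in larger and larger classes of solutions, and one is led to expect it without any restriction. Our purpose is to show that this expectation is false in every dimension $n\geqslant4$.

The paper is arranged as follows. Section \ref{s2} recalls the known results and states our theorem. Section \ref{s3} constructs a periodic solution in $\R^4$ and studies \eqref{main} with an additional source made of horizontal lines. In Section \ref{s4} we prove the theorem by pushing this source to infinity.

\section{Statement of the main result}\label{s2}

\subsection{Some known results}

Let $\ps=(n+2)/(n-2)$ if $n\geqslant3$, and $\ps=\infty$ if $n=2$. The first result is that of \cite{GS81}.

\begin{propABC}\label{A}
If $1<p\leqslant\ps$, then \eqref{main} has no solution.
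\end{propABC}

For larger exponents, the available theorems carry an extra hypothesis.

\begin{propABC}\label{B}
Let $p>1$. Then \eqref{main} has no solution with any one of the following properties:
\begin{itemize}
\item[(i)] $u$ is bounded on every strip $\{0<x_n<T\}$;
\item[(ii)] $u$ is non-decreasing in $x_n$;
\item[(iii)] $u$ is stable outside a compact set.
\end{itemize}
\end{propABC}

Bounded solutions were excluded by Dancer \cite{Dan92} for $(n-3)p<n+1$, by Farina \cite{Far07} in a wider range, and by Chen, Lin and Zou \cite{CLZ14} for all $p$. Sirakov and Souplet \cite{SS20} allowed some growth. Parts (i) and (ii) are due to Dupaigne, Sirakov and Souplet \cite{DSS22}, and Part (iii) to Dupaigne, Farina and Petitt \cite{DFP22}. Recent extensions can be found in \cite{SV25,LS26,CHZ26}. The unrestricted problem is recorded as open in \cite{SV25}. Li and Souplet \cite{LS26} point out that, for $n\geqslant3$, it is not known whether every classical solution is monotone.

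\subsection{Existence in dimensions four and higher}

Our result is the following.

\begin{theorem}\label{thm}
There exists $p_0\in(3,5)$ such that \eqref{main} has a classical solution for every $p\in(p_0,5)$ and every $n\geqslant4$.
\end{theorem}

For $n\geqslant4$, the existence question thus has the following answers.
\begin{center}
\begin{tabular}{c|c|c}
\hline
 & $1<p\leqslant\ps$ & $p_0<p<5$\\
\hline
solutions with (i), (ii) or (iii) & NO, Prop.~\ref{A} & NO, Prop.~\ref{B}\\
\hline
all solutions & NO, Prop.~\ref{A} & YES, Thm.~\ref{thm}\\
\hline
\end{tabular}
\end{center}
By Proposition \ref{B}, our solutions are unbounded on some strip and are not monotone. Hence the monotonicity question also has a negative answer.

\begin{remark}
We make no claim for $n=3$, or for supercritical exponents outside $(p_0,5)$. The number $p_0$ comes from a local bifurcation argument and is not explicit.
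\end{remark}

Since a solution can be extended trivially in new variables, it suffices to treat $n=4$. We construct solutions of $-\Delta u=u^p+f$, where $f\geqslant0$ is a superposition of horizontal lines. The main step replaces a part of $f$ by many thin closed loops, along which $u$ is a rescaled periodic solution. Bending these loops requires a new source. This source is again made of horizontal lines, has a small potential, and lies as far away as we wish. Iteration removes $f$ from every compact set.

The periodic solution is obtained by a zero-mass version of Dancer's bifurcation \cite{Dan01}. Concentration along curves, and the resonances that accompany it, are familiar from \cite{MM02,dPKW07,dPMP10}. We treat the resonance by a commutator argument in the spirit of Mourre \cite{Mou81}.

\section{Preliminaries}\label{s3}

We put $a=2/(p-1)$ and $\lx=(1+|x|^2)^{1/2}$. The exponent $p<5$ is always so close to $5$ that $1/2<a<0.51$. The letter $C$ denotes constants that may vary.

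\subsection{A periodic solution and its linearization}

Write points of $\R^4$ as $(y,t)\in\R^3\times\R$, and let $\partial_4=\partial_t$. ``Periodic'' means $1$-periodic in $t$. Integrals of periodic functions are taken over $\R^3\times(0,1)$.

Let $U_0$ be a positive radial solution of $-\Delta_yU_0=U_0^5$ in $\R^3$. We use two classical facts; see \cite{BE91}. The operator $-\Delta_y-5U_0^4$ has exactly one negative eigenvalue, which is simple and has a radial eigenfunction $\varphi$. Its decaying null solutions are spanned by the $\partial_jU_0$ and by $P_0=U_0/2+y\cdot\nabla U_0$. We dilate $U_0$ so that the negative eigenvalue is $-4\pi^2$.

\begin{lemma}\label{lemW}
For every $p<5$ close to $5$, the equation $-\Delta W=W^p$ has a positive periodic solution, radial in $y$ and even in $t$, such that
\[
W=U_0+b\varphi\cos2\pi t+O(b^2\ly^{-1}),\qquad 0<b\to0\ \text{ as }p\to5 .
\]
Moreover, there is $m>0$ such that, for $j\leqslant3$ and $|y|\geqslant1$,
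\begin{equation}\label{decay}
\big|\nabla^j(W-m/|y|)\big|\leqslant C|y|^{-2-\min(j,1)},\qquad |\nabla^jW_t|\leqslant Cb|y|^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
Consider $-\Delta_yW-\omega W_{tt}=W^p$ in integral form. We work in the space of continuous periodic functions with the stated symmetries and with norm $\sup\ly|W|$. The equation is smooth near $(W,p,\omega)=(U_0,5,1)$. Its linearization is a compact perturbation of the identity, with kernel spanned by $P_0$ and $\varphi\cos2\pi t$.

Prescribe the kernel component of $W-U_0$ to be $b\varphi\cos2\pi t$. The Lyapunov--Schmidt reduction leaves two equations $F_1=F_2=0$ in $(b,p,\omega)$, obtained by pairing with the two kernel elements. Translation by half a period shows that $F_1$ is even and $F_2$ is odd in $b$. At $(0,5,1)$ we have
\[
\partial_\omega F_1=0,\quad |\partial_pF_1|=\Big|\int U_0^5P_0\log U_0\Big|=\frac1{12}\int U_0^6,\quad |\partial_\omega(F_2/b)|=2\pi^2\int\varphi^2 .
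\]
Hence $F_1=F_2/b=0$ determines smooth even functions $p(b)$ and $\omega(b)$. Replacing $W$ by $\omega^{-a/2}W(\omega^{-1/2}y,t)$, we reduce to $\omega=1$.

The $t$-average of $W$ solves a radial Poisson equation with right-hand side $O(\ly^{-p})$. The rest of $W$ is the convolution of the oscillating part of $W^p$, which is $O(b\ly^{-p})$, with an exponentially decaying kernel. Local elliptic estimates then give \eqref{decay}. Finally, testing the equation with $W$ and with $y\cdot\nabla_yW$ yields
\[
\int W_t^2=\Big(\frac3{p+1}-\frac12\Big)\int W^{p+1}.
\]
Thus $p(b)<5=p(0)$ for small $b>0$, and every $p<5$ near $5$ is attained.
\end{proof}

From now on we write
\[
V=pW^{p-1},\quad L=-\Delta-V,\quad L_\theta=e^{-i\theta t}Le^{i\theta t},\quad P=aW+y\cdot\nabla_yW .
\]
Let $\Sigma=\{0\}\cup\{|\theta|\leqslant1,\ |\arg\theta|\leqslant\pi/4\}$. For $\theta\in\Sigma\cup(0,\pi]$, let $\cG_\theta$ be the inverse of $-\Delta_y-(\partial_t+i\theta)^2$ on periodic functions. On the mode $e^{2\pi ijt}$ it is the convolution with $e^{-s|y|}/(4\pi|y|)$, where $s=\pm(2\pi j+\theta)$ and $\operatorname{Re}s\geqslant0$.

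\begin{lemma}\label{lemF}
If $p$ is close enough to $5$, there is $\theta_0\in(0,1)$ with the following properties.
\begin{itemize}
\item[(i)] The periodic solutions of $L\phi=0$ that vanish as $|y|\to\infty$ are spanned by $\partial_1W,\dots,\partial_4W$.
\item[(ii)] For $\theta\in(0,\pi]\setminus\{\theta_0\}$, the operator $L_\theta:H^1_{\rm per}\to H^{-1}_{\rm per}$ is invertible, and $\|L_\theta^{-1}\|=O(\theta^{-6})$ as $\theta\to0$.
\item[(iii)] The kernel of $L_{\theta_0}$ is spanned by one function $e^{-i\theta_0t}\Phi$, and $\operatorname{Im}\int\overline\Phi\,\Phi_t\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider $T=I-V^{1/2}\cG_\theta V^{1/2}$ on $L^2_{\rm per}$. Since $V\leqslant C\ly^{-7/2}$, this operator is $C^1$ in $(\theta,b)$ up to $\theta=0$, and is holomorphic inside $\Sigma$. For $b=0$ it is invertible on $(0,\pi]$. So we only need to study $(\theta,b)$ near $(0,0)$, and $o(1)$ refers to this limit. We shall use the identity $T(V^{1/2}\psi)=V^{1/2}\cG_\theta L_\theta\psi$.

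\smallskip\noindent\textbf{Step 1}. On functions orthogonal to the radial ones, the kernel at $(0,0)$ has dimension three. By rotation invariance, the Schur complement of $T$ on the span of the $V^{1/2}\partial_jW$, $j\leqslant3$, is a scalar. For $\psi=\partial_jW$ we have $L_\theta\psi=-2i\theta\psi_t+\theta^2\psi$, with $\psi_t=O(b)$ and $\int\psi\psi_t=0$. Hence $T(V^{1/2}\psi)=o(\theta)$, and the scalar equals $\theta^2(\int(\partial_jU_0)^2+o(1))$. On this subspace the kernel at $\theta=0$ thus has dimension three, and $\|T^{-1}\|=O(\theta^{-2})$ for $\theta>0$.

\smallskip\noindent\textbf{Step 2}. On radial functions, the kernel at $(0,0)$ is spanned by the products of $V^{1/2}$ with $\varphi\cos2\pi t$, $P_0$ and $\varphi\sin2\pi t$. First order perturbation gives the Schur complement
\[
\begin{pmatrix}0&\alpha_1b&i\alpha_3\theta\\ \alpha_1b&\alpha_2\theta&0\\ -i\alpha_3\theta&0&0\end{pmatrix}+o(|\theta|+b).
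\]
Here $|\alpha_3|=2\pi\int\varphi^2$ and
\[
\alpha_1=-10\int U_0^3P_0\varphi^2=-4\pi^2\int\varphi^2,\qquad
\alpha_2=\frac1{4\pi}\Big(\int5U_0^4P_0\Big)^2=4\pi m_0^2,
\]
where $m_0=\lim_{|y|\to\infty}|y|P_0\ne0$. The value of $\alpha_1$ follows by differentiating the negative eigenvalue under dilations. The determinant is $-\alpha_2\alpha_3^2\theta^3+o((|\theta|+b)^3)$. Therefore, given a small $\epsilon>0$, $T$ is invertible when $|\theta|\geqslant\epsilon b$ and $(\theta,b)$ is small.

\smallskip\noindent\textbf{Step 3}. Let $|\theta|\leqslant2\epsilon b$. The upper left $2\times2$ block shows that the compression of $T$ to the complement of the third basis vector has an inverse of norm $O(1/b)$. In particular the radial kernel has dimension at most one, which proves (i).

Let $s(\theta)$ be the remaining scalar Schur complement, taken on $V^{1/2}W_t$. It is holomorphic, and real for real $\theta$. Scale invariance gives $LP=2W_{tt}$, so that
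\[
L_\theta(W_t+i\theta P)=\theta^2(W_t+2P_t)+i\theta^3P .
\]
The function $\theta\cG_\theta P$ is bounded and tends locally uniformly to $m_0$. Thus $T$ maps $V^{1/2}(W_t+i\theta P)$ to a vector of norm $O(|\theta|^2)$. The same holds for the transpose of $T$ and $W_t-i\theta P$. It follows that
\[
s(\theta)=\int V(W_t-i\theta P)\,\cG_\theta\big[\theta^2(W_t+2P_t)+i\theta^3P\big]+O(|\theta|^4/b).
\]
The functions $VW_t$ and $W_t+2P_t$ are $O(b)$ and have zero $t$-average. Also $\cG_0(VW_t)=W_t$ and
\begin{equation}\label{stiff}
\int W_t(W_t+2P_t)=-2(1-a)\int W_t^2 .
\end{equation}
Therefore, uniformly in the sector,
\[
\theta^{-2}s(\theta)=-2(1-a)\int W_t^2+\big(\alpha_2+O(\epsilon)+o(1)\big)\theta .
\]
By Cauchy's estimate, the left side has a positive derivative on $(0,\epsilon b]$. Since $\int W_t^2$ is of order $b^2$, it has exactly one zero $\theta_0$ there, and this zero is simple. For a suitably normalized kernel element, $s'(\theta_0)=2\operatorname{Im}\int\overline\Phi\Phi_t$. This gives (iii).

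For fixed $b$, we have $\|T^{-1}\|=O(\theta^{-2})$ as $\theta\to0$. Now (ii) follows from $L_\theta^{-1}=\cG_\theta+\cG_\theta V^{1/2}T^{-1}V^{1/2}\cG_\theta$.
\end{proof}

We now fix $p$ so close to $5$ that both lemmas hold and $\int W_t^2<\int(\partial_1W)^2$. These are the only conditions on $p_0$.

\subsection{Sources made of horizontal lines}

Let $H=\R^4_+$, and let $G$ be its Dirichlet Green operator. We call $x_4$ the height. For functions and for measures, set
\[
\|u\|=\sup|u|+\sup_{x,\,r\geqslant1}\Big(\frac1r\int_{B_r(x)\cap H}|u|^{7/2}\Big)^{2/7},\qquad
|\mu|_*=\sup_{x,\,r\geqslant1}\frac{|\mu|(B_r(x))}r .
\]
Let $X$ be the Banach space of all $u\in C(\overline H)$ with $\|u\|<\infty$.

\begin{lemma}\label{lemG}
With $A=\sup|G\mu|$, there holds
\begin{equation}\label{interp}
\|G\mu\|^{7/2}\leqslant C\big(A^{7/2}+A^{5/2}|\mu|_*+A^{1/2}|\mu|_*^3\big).
\end{equation}
Moreover $\|G(|u|^{p-1}\phi)\|\leqslant C\|u\|^{p-1}\sup|\phi|$ and $G(|u|^{p-1}\lx^{1/2})\leqslant C\|u\|^{p-1}\lx^{1/2}$.
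\end{lemma}

\begin{proof}
Given $s>0$, put $\varrho=\max(1,C|\mu|_*/s)$. The part of the potential coming from distances larger than $\varrho$ is at most $s/2$. If $\varrho\leqslant r$, the other part has integral at most $C\varrho^2r|\mu|_*$ over a ball of radius $r$. If $\varrho>r$, this ball has volume at most $Cr\varrho^3$. Hence
\[
\big|\{|G\mu|>s\}\cap B_r(x)\big|\leqslant Cr\big(|\mu|_*/s+(|\mu|_*/s)^3\big),
\]
and \eqref{interp} follows. Since $p-1>7/2$, both the supremum and the $|\cdot|_*$ norm of $|u|^{p-1}$ are at most $\|u\|^{p-1}$. Summation over dyadic annuli and \eqref{interp} give the other two bounds.
\end{proof}

A \textit{line measure} is a measure $f=\int\mathcal H^1|_l\,d\nu(l)$ with $f(B_r(x))\leqslant Cr^3$ for all balls. Here $\nu$ is a finite positive measure on the horizontal lines $l$ whose heights lie in some compact subset of $(1,\infty)$. Then $|f|_*$ is at most twice the mass of $\nu$, and $Gf\in X$ is uniformly continuous. We call $f$ \textit{diffuse} if $\nu$ gives no mass to any single direction.

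A \textit{ribbon} is a line measure that is a constant multiple of $\mathcal H^3$ on a set $Q+\R e$. Here $e$ is horizontal, and $Q$ is a closed rectangle of diameter at most one, orthogonal to $e$ and with a vertical side.

\begin{lemma}\label{lemR}
Let $I\Subset(1,\infty)$ be an open interval, and let $E\Subset\{x_1>\rho,\ x_4\in I\}$ be a non-empty open set. There is a smooth line measure $F$, supported in $\{x_1>\rho,\ x_4\in I\}$, such that $F+g$ is a diffuse line measure whenever $g\in C_c^\infty(E)$ and $\|g\|_{C^3}\leqslant1$.
\end{lemma}

\begin{proof}
Fix $(x_1,x_4)$ and write $x'=(x_2,x_3)$. Radon's inversion formula \cite{Hel99} reads
\[
g(x')=\int_{\mathbb S^1}\hat g(\omega,x'\cdot\omega)\,d\omega,
\]
where $4\pi\hat g(\omega,s)$ is $|D_s|$ applied to the Radon transform of $g$. We have $|\hat g|\leqslant C_E\langle s\rangle^{-2}$. It suffices to take $F=C_E\vartheta(x_1,x_4)\int_{\mathbb S^1}\langle x'\cdot\omega\rangle^{-2}d\omega$, with a cut-off function $\vartheta$ equal to one on the projection of $E$.
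\end{proof}

We say that $f$ has the \textit{reserve} $E$ if it is the sum of a line measure and of a term $\epsilon F+g$. Here $F$ is as above, $g\in C_c^\infty(E)$ and $\|g\|_{C^3}<\epsilon$. Adding a small element of $C_c^\infty(E)$ to such an $f$ gives a line measure with the same reserve. It preserves diffuseness and does not enlarge the support.

\begin{lemma}\label{lemD}
Let $f$ be a diffuse line measure and let $\epsilon>0$. There is a finite sum $f'$ of ribbons with pairwise disjoint height intervals, supported within distance $\epsilon$ of $\supp f$, such that $\|Gf'-Gf\|<\epsilon$.
\end{lemma}

\begin{proof}
We shall preserve the mass of $\nu$. By \eqref{interp}, it is then enough to approximate the potential uniformly.

First mollify $f$ at a small fixed scale. The potential of each mollified line is bounded, is uniformly continuous, and decays away from the line. Next approximate $\nu$ weakly by finitely supported measures on $\supp\nu$. The potentials converge locally uniformly. They are also uniformly small at infinity in the limit. Indeed, the lines that meet a fixed ball and pass near a distant point have their directions in a small cap, and $f$ is diffuse. So the convergence is uniform.

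We are left with finitely many smooth measures, say $N$, each invariant along a line. Cut their three-dimensional cross-sections into cubes of side $s$, using a common grid of heights. Divide each height interval of this grid into $2N+1$ equal parts. In each cube of the $i$-th measure, move the mass to a vertical rectangle of width $s$ that occupies the part number $2i$. As $s\to0$, the cross-section measures converge weakly and give mass at most $C_Nr^2$ to balls of radius $r$. Hence their potentials converge uniformly.
\end{proof}

\subsection{States and their perturbations}

Fix a small constant $\varepsilon_0>0$. A \textit{state} is a pair $(u,f)$, with $u\in X$ and $f$ a line measure, such that
\[
u=G(u_+^p+f),\qquad\|Gf\|<\varepsilon_0^2,\qquad\|u\one_{\{|x|>r\}}\|\leqslant\varepsilon_0\ \text{ for some }r .
\]
In particular $u\geqslant0$, and $u=0$ on $\partial H$. A state may be large on a compact set, and it may be degenerate.

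\begin{lemma}\label{lemS}
Let $(u,f)$ be a state, let $E\Subset H$ be a non-empty open set, and let $\epsilon>0$. There are $r,\epsilon'>0$ and a continuous map $w\mapsto(v,g)$, defined on
\[
\mathcal W=\big\{w\in X:\ \|w\|\leqslant\varepsilon_0/2,\ |w-Gf|\leqslant\epsilon'\lx^{1/2}\big\},
\]
with $v\in X$ and $g$ in a finite-dimensional subspace of $C_c^\infty(E)$, such that
\[
v=G(v_+^p+g)+w,\quad\|g\|_{C^3}\leqslant\epsilon,\quad|v-u|\leqslant\epsilon\lx^{1/2},\quad\|v\one_{\{|x|>r\}}\|\leqslant\varepsilon_0 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lemG}, $u$ differs by $O(\varepsilon_0^2)$ in $X$ from the potential of a compactly supported bounded function. Hence we can choose $r$ so large that $E\Subset B_r$ and $\|u\one_{\rm out}\|\leqslant C\varepsilon_0^2$. Here ``in'' and ``out'' refer to $\overline B_r$. The equation then gives $\|\one_{\rm out}G(\one_{\rm in}u^p)\|\leqslant C\varepsilon_0^2$.

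Let $Y=C(\overline B_r\cap\overline H)$. Take $\phi\in Y$ near $u$, a small $g$, and $\|w\|\leqslant\varepsilon_0/2$. The equation
\[
v=G(\one_{\rm in}\phi_+^p+\one_{\rm out}v_+^p+g)+w
\]
is a contraction for $\one_{\rm out}v$ in the ball of radius $\varepsilon_0$. This is true both for $\|\cdot\|$ and for the weighted norm $\sup\lx^{-1/2}|\cdot|$. It remains to solve $\phi-v=0$ in $Y$.

This equation is $C^1$ in $(\phi,g)$. Let $(\phi,g)\to(u,0)$, and let $w\to Gf$ in the weighted norm. Then $v\to u$ and $G|v_+^{p-1}-u^{p-1}|\to0$ in that norm. So the derivative converges in operator norm to
\[
(\dot\phi,\dot g)\mapsto\dot\phi-\widetilde G(\one_{\rm in}pu^{p-1}\dot\phi+\dot g),\qquad
\widetilde G=\sum_{j\geqslant0}(G\one_{\rm out}pu^{p-1})^jG .
\]
In $\dot\phi$ this is a compact perturbation of the identity, and $\widetilde G$ has a symmetric kernel.

Suppose that a measure $\mu$ annihilates the range, and put $\zeta=\widetilde G\mu$. Then $\zeta=0$ in $E$ and $\mu=\one_{\rm in}pu^{p-1}\zeta$. Thus $-\Delta\zeta=pu^{p-1}\zeta$ in $H$. A solution of a Schr\"odinger equation with bounded potential that vanishes in an open set is zero \cite{JK85}. Hence $\mu=0$. The derivative is therefore onto, even when $\dot g$ is restricted to a suitable finite-dimensional space. The contraction proof of the implicit function theorem now gives the required map.
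\end{proof}

\section{Proof of the main result}\label{s4}

\subsection{Reduction to the removal of one ribbon}

The heart of the proof is the following statement.

\begin{proposition}\label{key}
Let $I\Subset(1,\infty)$ be an open interval and let $(u,f^0+f^1)$ be a state. Assume that $f^0$ is a ribbon contained in the slab $\{x_4\in I\}$. Assume that $f^1$ is a line measure that vanishes in this slab and has a reserve $E$. Then, for all $\rho,\epsilon>0$, there is a state $(u',f^1+g+f^2)$ such that:
\begin{itemize}
\item[(i)] $g\in C_c^\infty(E)$ and $\|g\|_{C^3}\leqslant\epsilon$;
\item[(ii)] $f^2$ is a diffuse line measure supported in $\{x_4\in I\}\setminus B_\rho$;
\item[(iii)] $|u'-u|\leqslant\epsilon$ at the points of $B_\rho\cap H$ whose distance to $\supp f^0$ is at least $\epsilon$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm}, assuming Proposition \ref{key}]
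We construct states $(u_j,f_j)$ such that $f_j$ is diffuse, has a reserve, and vanishes in $B_{j+2}$. For $f_1$ we take a small multiple of a function $F$ from Lemma \ref{lemR}. The contraction principle gives a small $u_1$, which is positive in $H$. We pass from $j$ to $j+1$ in three moves.

First, choose $E$ and $F$ by Lemma \ref{lemR}, at heights exceeding by one both $j+3$ and all heights in $\supp f_j$. Apply Lemma \ref{lemS} with the old reserve and with $w=G(f_j+\epsilon F)$, for a small $\epsilon>0$. We obtain a state with source $(f_j+g)+\epsilon F$.

Second, apply Lemma \ref{lemS} to this state with the new reserve $E$. By Lemma \ref{lemD}, we can replace $f_j+g$ by finitely many ribbons that lie outside $B_{j+1}$. They occupy disjoint slabs, which do not meet $\supp F$.

Third, remove these ribbons one at a time by Proposition \ref{key}, with $\rho=j+3$. The hypotheses persist, because each new source stays in the slab of the ribbon that it replaces. The resulting state is $(u_{j+1},f_{j+1})$.

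Each of these finitely many operations changes the solution on $B_j\cap H$ as little as we wish. We can thus arrange that $|u_{j+1}-u_j|\leqslant2^{-j-1}u_1(e_4/2)$ there. Then $u_j$ converges locally uniformly in $\overline H$ to some $u\geqslant0$, with $u(e_4/2)>0$ and $u=0$ on $\partial H$. It solves $-\Delta u=u^p$ in the sense of distributions. By elliptic regularity and the strong maximum principle, $u$ is a classical solution of \eqref{main}.
\end{proof}

The rest of the paper proves Proposition \ref{key}. After a horizontal rigid motion and an enlargement of $\rho$, the ribbon $f^0$ has constant density $\mu_0$ on $Q+\R e_1$, where $Q$ lies in the $(x_3,x_4)$-plane.

\subsection{The equation along a closed curve}

Fix a smooth closed convex curve in the $(x_1,x_2)$-plane that contains the segment $[-4e_1,4e_1]$. Let $\gamma(s)$ be its dilation by a large factor $R$, parametrized by arclength, with $\gamma(s)=se_1$ for $|s|\leqslant4R$. Let $\mathbf n$ be its unit normal in that plane. Choose a smooth periodic angle $\alpha\in[\pi/8,3\pi/8]$, a fixed function of $s/R$, whose derivative vanishes only in $|s|<R$. Put
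\[
n_1^0=\cos\alpha\,\mathbf n+\sin\alpha\,e_3,\qquad n_2^0=-\sin\alpha\,\mathbf n+\cos\alpha\,e_3 .
\]
For a large integer $M$, let $\lambda=\operatorname{length}(\gamma)/M$. We use the parameters
\[
\ell=\lambda^{1/4},\quad K=\ell/\lambda,\quad\theta_1=\lambda^{1/50},\quad\theta_2=\lambda^{1/100},\quad k=1000,\quad\tfrac12<a_2<a_1<a .
\]
Until Subsection \ref{last}, $R$ is fixed and $\lambda\to0$. Constants may depend on $R$ unless we say otherwise. The symbol $\lesssim$ means an inequality up to a factor $C|\log\lambda|^C$. Functions of $t$ are $M$-periodic, and $\delta\phi(t)=\phi(t+1)-\phi(t)$. We write $\chi_s(y)=\chi(|y|/s)$, where $\chi$ is a cut-off function equal to one on $[0,1]$ and to zero beyond $3/2$.

Fix $\xi\in Q$. Let $\Gamma(t)$ be a closed curve near $\Gamma^0(t)=\xi+\gamma(\lambda t)$, and put $\sigma=|\Gamma'|$ and $n_4=\Gamma'/\sigma$. Let $n_1,n_2$ be the last two vectors obtained by orthonormalizing $(e_4,n_4,n_1^0,n_2^0)$. They are horizontal. Complete the frame by a vector $n_3$ near $e_4$. Define
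\[
\Psi(y,t)=\Gamma+\sigma\sum_{j\leqslant3}y_jn_j,\qquad\kappa_j=\frac{\Gamma''\cdot n_j}\sigma\ \ (j\leqslant4),\qquad\Omega_{ij}=n_j'\cdot n_i\ \ (i,j\leqslant3).
\]
Set $J=1-\sum_{j\leqslant3}\kappa_jy_j$ and $\mathbf X=(-\kappa_4y-\Omega y,1)$. The Jacobian of $\Psi$ is $\sigma^4J$, and $D\Psi\,\mathbf X=\sigma Jn_4$. Hence, if $u\circ\Psi=\sigma^{-a}U$, then
\begin{equation}\label{lap}
\sigma^{a+2}J\,(\Delta u)\circ\Psi=\Delta U+\dv\mathbf q(U)+(2-a)\kappa_4\partial_\tau U,
\end{equation}
where
\[
\partial_\tau U=J^{-1}(\mathbf X\cdot\nabla U-a\kappa_4U),\qquad\mathbf q(U)=\big((J-1)\nabla_yU,-U_t\big)+\mathbf X\,\partial_\tau U .
\]
The part of $\dv\mathbf q(W)+(2-a)\kappa_4\partial_\tau W+(J-1)W^p$ that is linear in $(\kappa,\Omega)$ and free of their derivatives is
\[
\Lambda(\kappa)=\sum_{j\leqslant3}\kappa_j(2y_jW_{tt}-\partial_jW)-\kappa_4(W_t+2P_t).
\]
By parity and \eqref{stiff}, we have $\int\Lambda(\kappa)\nabla W=\mathcal T\kappa$ for constant $\kappa$. The matrix $\mathcal T$ is diagonal and invertible, with
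\[
\mathcal T_{jj}=\int\big(W_t^2-(\partial_jW)^2\big)\quad(j\leqslant3),\qquad\mathcal T_{44}=2(1-a)\int W_t^2 .
\]

Next we choose smooth periodic functions $Z_1,\dots,Z_4$ such that $\int Z_l\partial_jW$ is one for $j=l$ and zero otherwise. For $Z_1$, integrate $\partial_1W$ in $y_2$, multiply by a radial cut-off function of $(y_1,y_3)$, and normalize. For $l\geqslant2$, do the same with $\partial_lW$, exchanging the roles of $y_1$ and $y_2$. These line integrals do not vanish identically. This follows from \eqref{decay} if $l\leqslant3$, and from the Fourier slice theorem if $l=4$.

Let $Z_0$ be a large multiple of the sum of the two cut-off functions. Then $\int Z_0\nabla W=0$. Moreover, if $c_0\geqslant\max_{l\geqslant1}|c_l|$, then $\sum_{l=0}^4c_lZ_l$ is a sum of two non-negative functions, one independent of $y_1$ and the other of $y_2$.

The curve and the coefficients $c_l$ will be determined by a trigonometric polynomial $B(t)\in\R^4$, with frequencies in $[-\theta_2,\theta_2]$, such that
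\begin{equation}\label{Bb}
|B^{(j)}|\leqslant\lambda^{a_2}K^{-j-1}\qquad(0\leqslant j<k).
\end{equation}
On $|\lambda t|\leqslant4R$, solve the differential equation $\mathcal T\kappa=B$ for a curve with the Cauchy data of $\Gamma^0$ at $t=0$. Join this curve to $\Gamma^0$ by a cut-off function of $\lambda t$ on $2R\leqslant|\lambda t|\leqslant3R$. This defines $\Gamma$. Put
\[
c=(c_1,\dots,c_4)=B-\mathcal T\kappa,
\]
which vanishes for $|\lambda t|\leqslant2R$. Since $|B|\leqslant\lambda^{a_2+3/4}=o(\lambda\ell)$, integration gives
\begin{equation}\label{close}
|\Gamma-\Gamma^0|=o(\ell),\qquad|\Gamma'-(\Gamma^0)'|+|\kappa-\kappa^0|+|\Omega-\Omega^0|=o(\lambda),
\end{equation}
where $\kappa^0,\Omega^0$ belong to $\Gamma^0$. In particular $\kappa_4=o(\lambda)$ and $|c|\leqslant C_1\lambda/R$, with $C_1$ independent of $R$. We let $c_0$ be $C_1\lambda/R$ times a fixed cut-off function of $\lambda t/R$, equal to zero on $[-1,1]$ and to one outside $[-2,2]$. By \eqref{Bb} and Bernstein's inequality,
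\begin{equation}\label{kap}
\big|\partial_t^j(\kappa,\Omega,c,c_0)\big|\leqslant
\begin{cases}
C\lambda K^{-j}&\text{if }j<k,\\
C\lambda^2&\text{if }j=1,\\
C\theta_2\lambda^{a_2}K^{-k}&\text{if }k\leqslant j\leqslant k+2 .
\end{cases}
\end{equation}

Suppose now that a function $\tilde v$ is given near the curve, with
\begin{equation}\label{vt}
\tilde v\geqslant1/C,\qquad|\nabla^j\tilde v|\leqslant C\ell^{-j}\quad(j\leqslant k+1).
\end{equation}
On $D=\{|y|\leqslant4K\}$, the function $\eta=\sigma^a\tilde v\circ\Psi$ is comparable to $\lambda^a$. It satisfies $|\nabla^j\eta|\leqslant C\lambda^aK^{-\min(j,k)}$ for $j\leqslant k+1$. For $U=W+\phi$, put
\[
\begin{split}
h(\phi,\eta)={}&\dv\big(\chi_{2K}\mathbf q(U)\big)\\
&+\chi_{2K}\Big[(2-a)\kappa_4\partial_\tau U+J(U+\eta)^p-W^p-V\phi+\sum_{l=0}^4c_lZ_l\Big].
\end{split}
\]
By \eqref{lap}, the equation $L\phi=h(\phi,\eta)$ on $\{|y|\leqslant2K\}$ means that $-\Delta u=(u+\tilde v)^p+f_\xi$. Here
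\begin{equation}\label{sheet}
f_\xi=\Psi_*\Big(\sigma^{2-a}\sum_{l=0}^4c_lZ_l\,dy\,dt\Big).
\end{equation}
In \eqref{sheet} we let $y$ range over all of $\R^3$. Thus $f_\xi$ is a positive superposition of complete horizontal lines.

\subsection{Linear theory}

Every $M$-periodic function has a decomposition $\phi=\sum_\theta e^{i\theta t}\phi_\theta$, with $\phi_\theta$ periodic and $\theta\in(2\pi/M)\mathbb Z\cap(-\pi,\pi]$. Let $\Pi_i$ retain the terms with $|\theta|\leqslant\theta_i$, for $i=1,2$. These projections commute with $L$ and $\delta$. For functions of $t$ alone, let $\overline\Pi$ be the ordinary Fourier projection to $[-\theta_2,\theta_2]$.

A multiplier in $\theta$, possibly operator-valued, acts as a convolution over integer translations. If its supremum and its variation are at most $A$, summation by parts bounds the $n$-th coefficient by $CA/(1+|n|)$ for $|n|\leqslant M/2$. Its norm for estimates that are uniform in $t$ is then $\lesssim A$. In particular, in such norms,
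\begin{equation}\label{mult}
\|\delta^j\Pi_i\phi\|\lesssim\theta_i^j\|\phi\|,\qquad\|(1-\Pi_i)\phi\|\lesssim\theta_i^{-j}\|\delta^j\phi\| .
\end{equation}
In the same way, $\sup|\partial_t^j\overline\Pi\phi|\lesssim\sup|\delta^j\phi|$.

Let $d(y)$ be one plus the distance from $y$ to the union of the $y_1$- and $y_2$-axes. Let $|\phi|_s(y,t)$ be the $C^s$ norm of $\phi$ on the unit ball around $(y,t)$, within its domain. Put
\[
[\phi]=|\phi|_0+d\,|\nabla\phi|_{3/2}.
\]
Note that $[W]\leqslant C\ly^{-1}$. We say that $h$ has \textit{size} $(A_1,A_2)$ if $h=h_0+\dv\mathbf h$, with both terms supported in $\{|y|\leqslant3K\}$ and
\[
|h_0|_{1/2}\leqslant A_1\ly^{-7/2}+A_2d^{-2},\qquad|\mathbf h|_{3/2}\leqslant A_2d^{-1}.
\]

\begin{lemma}\label{low}
There is a linear operator $\mathcal S$, commuting with $\delta$, with the following property. If $h=\Pi_2h$ has size $(A_1,A_2)$, then $\phi=\mathcal Sh$ satisfies
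\[
\phi=\Pi_2\phi,\qquad L\phi=h-\sum_{l=1}^4\mu_l(t)V\partial_lW,\qquad[\phi]\lesssim A_1\ly^{-1}+A_2\ \text{ on }D,
\]
for some functions $\mu_l=\overline\Pi\mu_l$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the Newtonian potential in $\R^4$. Write $d'=d(y')$, and integrate over $|y'|\leqslant3K$. Integrating first along each of the two axes, we find for $|y|\leqslant5K$ that
\[
\int\Big(\frac{d'^{-2}}{|y-y'|}+\frac{d'^{-1}}{|y-y'|^2}\Big)dy'\lesssim1,\qquad
\int\Big(\frac{d'^{-2}}{|y-y'|^2}+\frac{d'^{-1}}{\langle y-y'\rangle^3}\Big)dy'\lesssim\frac1d .
\]
Together with local Schauder estimates, these give $[\mathcal Nh]\lesssim A_1\ly^{-1}+A_2$ on $D$, and $|\mathcal Nh|\lesssim A_1+A_2$ everywhere. The estimate for the term in $A_1$ needs no condition on the support.

Put $Y_l=V\partial_lW$. For $0\leqslant\theta\leqslant\theta_2$, we solve
\[
\phi_\theta-\cG_\theta\Big(V\phi_\theta-\sum_lY_l\int Y_l\phi_\theta\Big)=(\mathcal Nh)_\theta .
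\]
Negative $\theta$ are treated by conjugation. On bounded periodic functions, the operator on the left is a compact perturbation of the identity. It is injective at $\theta=0$. Indeed, testing the homogeneous equation with the $\partial_jW$ gives $\int Y_l\phi_0=0$ for all $l$, and Lemma \ref{lemF}(i) then gives $\phi_0=0$.

This operator is norm-continuous on $\Sigma$ and holomorphic inside. So its inverse is bounded for small $\theta$, and has derivative $O(1/\theta)$ on the real axis. The resulting multiplier has variation $O(\log M)$, whence $|\phi|+|\mu_l|\lesssim A_1+A_2$. We conclude from $\phi=\mathcal N(h+V\phi-\sum\mu_lY_l)$ and $V\leqslant C\ly^{-7/2}$.
\end{proof}

With the weight $\varpi=\lambda^{a_1}\ly^{-1}+\lambda^{0.99}$, we shall consider functions $\phi$ on $D$ such that
\begin{equation}\label{phib}
[\delta^j\phi]\leqslant\varpi K^{-j}\quad(0\leqslant j<k),\qquad[\delta^k\phi]\leqslant\lambda^{a_1}K^{-k}.
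\end{equation}
Since $\varpi=o(\ly^{-1})$ on $D$, the function $U=W+\phi$ is then comparable to $W$. Let $h'$ be the derivative of $h(\phi,\eta)$ with respect to $\phi$. Fix a real $Z_*\in C_c^\infty(\R^3\times(0,1))$ with $\int Z_*\Phi\ne0$. A \textit{control} is a function
\[
g^*=\sum_{R/2\leqslant\lambda n\leqslant R}g_nZ_*(y,t-n).
\]

\begin{lemma}\label{high}
Assume \eqref{Bb}, \eqref{vt} and \eqref{phib}. For each $f\in C^{1/2}$ supported in $\{|y|\leqslant3K\}$, there are a function $\psi$ and a control $g^*$ such that
\[
\Pi_1\psi=0,\quad(1-\Pi_1)(L\psi-h'\psi-g^*-f)=0,\quad\|\psi\|_{C^{5/2}}+\max|g_n|\leqslant\lambda^{-3}\|f\|_{C^{1/2}} .
\]
They depend continuously on $f$ and on the coefficients of $h'$.
\end{lemma}

\begin{proof}
Up to lower order terms containing $\kappa_4$, whose norm from $H^1$ to $H^{-1}$ is $o(\lambda)$, the operator $L-h'$ equals
\[
\widetilde L=-\dv(A\nabla\,\cdot\,)-\widetilde V .
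\]
Here $A$ is real and symmetric, and $\widetilde V$ is real. By \eqref{kap} and \eqref{phib},
\begin{equation}\label{coef}
|A-I|+|\widetilde V-V|\leqslant C\ell,\qquad|\delta A|+|\delta\widetilde V|\leqslant C(K\lambda^2+\lambda^{1/2}/K)=o(\lambda).
\end{equation}

\smallskip\noindent\textbf{Step 1}. Consider a sequence $\lambda\to0$ and functions $\psi$, bounded in $H^1$, such that $\Pi_1\psi=0$ and $(1-\Pi_1)\widetilde L\psi=o(\lambda)$ in $H^{-1}$. Suppose that the pairings of $\psi$ with the functions $Z_*(y,t-n)$ used in controls tend to zero in the square-sum norm. We claim that $\psi\to0$ in $H^1$.

By \eqref{coef}, $L\psi=O(\ell)$ in $H^{-1}$. Since $\ell\theta_1^{-6}\to0$, Lemma \ref{lemF} shows that
\[
\psi=z_+(t)\Phi+z_-(t)\overline\Phi+o(1)\quad\text{in }H^1,
\]
where $z_\pm$ are bounded in $L^2(0,M)$ and have frequencies tending to zero. Fix a smooth function $\zeta$ on $\R/\mathbb Z$ with $\int_0^1\zeta^2=1$, such that $\zeta(t/M)$ is supported in $R/2<\lambda t<R$. Multiply the $n$-th pairing by $\zeta(n/M)$. The contributions of $z_+$ and $z_-$ have frequencies near $\theta_0$ and $-\theta_0$, so they are asymptotically orthogonal. Since $\int Z_*\Phi\ne0$, Parseval's identity gives
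\begin{equation}\label{obs}
\int_0^M\zeta(t/M)^2|z_\pm|^2dt\to0 .
\end{equation}

Let $\beta(\theta)$ be a fixed smooth multiplier, equal to one near $\theta_0$ and to zero near $0$ and $-\theta_0$. Put $\psi_+=\beta\psi$. The convolution coefficients of $\beta$ decay rapidly. So \eqref{coef} gives $[\widetilde L,\beta]=o(\lambda)$, and therefore $\widetilde L\psi_+=o(\lambda)$. Choose $\vartheta$ on $\R/\mathbb Z$ with $\vartheta'=1-\zeta^2$. Test with $\vartheta(t/M)\overline{\psi_+}$ and take imaginary parts. We get
\[
\frac1M\iint\vartheta'(t/M)\operatorname{Im}\big(\overline{\psi_+}(A\nabla\psi_+)_4\big)\,dy\,dt=o(\lambda).
\]
As $M\lambda$ is constant, Lemma \ref{lemF}(iii) yields $\int_0^M(1-\zeta(t/M)^2)|z_+|^2dt\to0$. With \eqref{obs}, this gives $z_+\to0$. The same argument applies to $z_-$, and the claim follows.

\smallskip\noindent\textbf{Step 2}. By Step 1, the adjoint of the map
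\[
(\psi,(g_n))\mapsto(1-\Pi_1)(L\psi-h'\psi-g^*),\qquad\Pi_1\psi=0,
\]
is bounded below by $\lambda/C$. Hence this map is onto $(1-\Pi_1)H^{-1}$. The solution of least norm depends continuously on the data. Its norm is at most $C\lambda^{-1}\|f\|_{L^2}\leqslant C\lambda^{-21/8}\sup|f|$. It satisfies
\[
\big(1-\Delta-(1-\Pi_1)h'\big)\psi=(1+V)\psi+(1-\Pi_1)(f+g^*).
\]
The coefficients of $h'$ are $O(\ell)$ in $C^{1/2}$. By a Neumann series, the operator on the left has a uniformly bounded inverse from $H^{-1}$ to $H^1$, from $L^4$ to $W^{2,4}$, and from $C^{1/2}$ to $C^{5/2}$. The embeddings $H^1\subset L^4$ and $W^{2,4}\subset C^{1/2}$ finish the proof.
\end{proof}

\subsection{The nonlinear problem along one curve}

Let $\mathcal A$ be the set of all $(\phi,B,\psi,g^*)$ that satisfy \eqref{Bb}, \eqref{phib} and
\[
\|\psi\|_{C^{5/2}(D)}+\max|g_n|\leqslant\lambda^{735}.
\]
Let $\mathcal Z$ be the ball of radius $\lambda^{1000}$ in $C^{1/2}(D)$. These sets are convex. They are compact in the topologies obtained by lowering the H\"older exponents by $1/4$, and continuity refers to these topologies.

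\begin{proposition}\label{inner}
Let $\lambda$ be small. For $\tilde v$ satisfying \eqref{vt} and $z\in\mathcal Z$, there is a map of $\mathcal A$ into itself, jointly continuous in all the data, whose fixed points satisfy
\begin{equation}\label{inn}
L(\phi+\psi)=h(\phi+\psi,\eta+z)+g^*\quad\text{in }D .
\end{equation}
\end{proposition}

\begin{proof}
Write $U=W+\phi$, $K_1=\lambda^{-2/3}$ and
\begin{gather*}
h=h(\phi,\eta),\qquad h_1=h(\phi+\psi,\eta+z)-h,\qquad h_2=\Pi_1(h_1+g^*),\\
\mathcal E=L\phi-h,\qquad\mathcal B=\overline\Pi\int_{\R^3}\chi_{K_1}(\Pi_2\mathcal E-h_2)\nabla U\,dy .
\end{gather*}
The map replaces $\phi$ by $\mathcal S(\Pi_2h+h_2)$ and $B$ by $B+\mathcal B$. It replaces $(\psi,g^*)$ by the pair that Lemma \ref{high} associates with
\[
f=(1-\Pi_2)h+h_1-h'\psi .
\]
For fixed $\lambda$, all these operations are continuous. We check the bounds in three steps, and identify the fixed points in a fourth.

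\smallskip\noindent\textbf{Step 1}. We claim that, up to constant factors,
\begin{equation}\label{hsize}
\delta^jh\ \text{ has size }\
\begin{cases}
K^{-j}(\lambda^a,\lambda)&\text{if }j<k,\\
K^{-k}(\lambda^a,\theta_2\lambda^{a_2})&\text{if }j=k .
\end{cases}
\end{equation}
Consider first $j=0$. We have
\[
d\,|\mathbf q(U)|_{3/2}+d^2|\kappa_4\partial_\tau U|_{1/2}\leqslant C\lambda\ly[U]\leqslant C\lambda,\qquad|c_lZ_l|_{1/2}\leqslant C\lambda d^{-2}.
\]
The remaining terms of $h$ are
\[
J\big[(U+\eta)^p-U^p\big]+(J-1)U^p+\big[U^p-W^p-V\phi\big].
\]
They are bounded by $C(\lambda^a\ly^{1-p}+\lambda^{a+2}+\lambda\ly^{2-p})$, and $\lambda^{a+2}\leqslant\lambda K^{-2}$.

For $j\geqslant1$, use the product and chain rules for differences. The operator $\delta$ annihilates $W$ and the $Z_l$. By \eqref{kap} and \eqref{phib}, each difference gains a factor $K^{-1}$, with two exceptions when $j=k$. If all differences fall on $\kappa$, $\Omega$ or $c$, the factor $\lambda$ is replaced by $\theta_2\lambda^{a_2}$. If all fall on $\phi$, we get a term of size $CK^{-k}(0,\ell\lambda^{a_1})$. This is because $\lambda\ly\leqslant C\ell$, and because the $\phi$-derivative of the last display is $O(\lambda^{1/2}d^{-2})$. This proves \eqref{hsize}.

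\smallskip\noindent\textbf{Step 2}. By \eqref{mult} and \eqref{hsize}, $|(1-\Pi_2)h|_{1/2}\lesssim(\theta_2K)^{-k}=\lambda^{740}$. Also $|h_1-h'\psi|_{1/2}\leqslant C\lambda^{1000}$. Thus Lemma \ref{high} gives the required bound for the new $(\psi,g^*)$.

Since $\theta_1K=\lambda^{-0.73}$, we have
\begin{equation}\label{h2}
|\delta^jh_2|_{1/2}\lesssim\theta_1^j\lambda^{735}\leqslant\lambda^5K^{-j}\qquad(j\leqslant k).
\end{equation}
Lemma \ref{low} now gives \eqref{phib} for the new $\phi$. The logarithms are absorbed because $a_1<a<a_2+1/100$.

\smallskip\noindent\textbf{Step 3}. Call a function of $t$ \textit{negligible} if its $j$-th derivative is $\lesssim\lambda^{a_1}K^{-j-1}$ for all $j<k$. We show that $B+\mathcal B$ is negligible. Since $a_2<a_1$, this gives \eqref{Bb} for the new $B$.

Any bound $\lambda^{1.3}K^{-j}$ is sufficient. For $j<k$ we shall use $|\delta^j\nabla U|\leqslant CK^{-j}\ly^{-1}d^{-1}$, together with
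\begin{equation}\label{ints}
\int_{|y|\leqslant2K_1}\ly^{-1}d^{-2}dy\lesssim1,\qquad\int_{|y|\leqslant2K_1}\varpi d^{-2}dy\lesssim\lambda^{0.32}.
\end{equation}

The term containing $h_2$ is negligible by \eqref{h2}. Next, $\Pi_2\mathcal E$ may be replaced by $\mathcal E$. Indeed, the product of $(1-\Pi_2)\mathcal E$ with the periodic function $\chi_{K_1}\nabla W$ is annihilated by $\overline\Pi$. Its product with $\nabla\phi$ is negligible by \eqref{ints}, since
\[
|\delta^j(1-\Pi_2)\mathcal E|\lesssim\theta_2^{-1}\sup_t|\delta^{j+1}\mathcal E|\lesssim\theta_2^{-1}\lambda^{1/2}K^{-j-1}d^{-1}.
\]
On the support of $\chi_{K_1}$, write
\[
\mathcal E=\big[-\Delta U-(U+\eta)^p\big]-\mathcal R_0-\mathcal R_1,\qquad\mathcal R_0=\Lambda(\kappa)+\sum_{l=0}^4c_lZ_l .
\]

For the bracket we use the identity
\[
\big[-\Delta U-(U+\eta)^p\big]\partial_lU=\dv\Theta_l+(U+\eta)^p\partial_l\eta,
\]
where
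\[
\Theta_l=-\partial_lU\,\nabla U+\Big(\frac{|\nabla U|^2}2-\frac{(U+\eta)^{p+1}}{p+1}\Big)e_l .
\]
Integration against $\chi_{K_1}dy$ produces three terms. The one containing $\partial_l\eta$ has $j$-th difference $O(\lambda^aK^{-j-1})$. The one containing $\nabla\chi_{K_1}$ has $j$-th difference $\lesssim K_1^{-2}K^{-j}$. The third is $\partial_t\int\chi_{K_1}\Theta_l\cdot e_4\,dy$. In the $(j+1)$-st difference of this last integral, every term contains a difference of $\phi$ or of $\eta$. By \eqref{phib} and \eqref{ints}, that difference is $\lesssim\lambda^{a_1}K^{-j-1}$. So all three terms are negligible after applying $\overline\Pi$.

The remainder $\mathcal R_1$ consists of terms involving $\phi$ or $\eta$, terms at least quadratic in $(\kappa,\Omega)$, and terms involving $(\kappa',\Omega')$. From \eqref{lap} and \eqref{kap} we get, for $j<k$,
\[
|\delta^j\mathcal R_1|\leqslant C\big(\lambda\ly\varpi+\lambda^{a_1}/K\big)K^{-j}d^{-1},\qquad|\delta^j\mathcal R_0|\leqslant C\lambda K^{-j}d^{-2}.
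\]
By \eqref{ints}, the contributions of $\mathcal R_1\nabla U$ and $\mathcal R_0\nabla\phi$ are negligible.

In the integral of $\mathcal R_0\nabla W$, removing $\chi_{K_1}$ costs $O(\lambda K_1^{-1}K^{-j})$. What remains is a linear combination of the $\kappa_j(t)$ and $c_l(t)$, with smooth periodic coefficients. Their non-zero Fourier modes contribute to $\overline\Pi$ only through frequencies of $\kappa_j$ and $c_l$ near $2\pi\mathbb Z\setminus\{0\}$. These are controlled by the $k$-th derivatives in \eqref{kap}, so they are negligible. The mean values give $\overline\Pi(\mathcal T\kappa+c)=B$. Hence $\mathcal B=-B$ up to negligible terms.

\smallskip\noindent\textbf{Step 4}. At a fixed point, $\mathcal B=0$ and $\Pi_2\mathcal E-h_2=-\sum\mu_lV\partial_lW$. Let $\mathcal M$ be the positive definite matrix $(\int V\partial_lW\partial_jW)$. Since $\mu=\overline\Pi\mu$, the equation $\mathcal B=0$ gives $\|\mathcal M\mu\|_{L^2}=o(1)\|\mu\|_{L^2}$. Thus $\mu=0$. We obtain
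\[
L\phi=\Pi_2h+\Pi_1(h_1+g^*),\qquad L\psi=(1-\Pi_2)h+(1-\Pi_1)(h_1+g^*).
\]
The sum of these equations is \eqref{inn}.
\end{proof}

\subsection{Removal of the ribbon}\label{last}

We can now prove Proposition \ref{key}. We shall choose first $R$ large and then $\lambda$ small.

\smallskip\noindent\textbf{Step 1. The loops}. Apply Lemma \ref{lemS} to $(u,f^0+f^1)$ and $E$, with a tolerance that is sufficiently small in terms of $\epsilon$, $\rho$ and the state. In particular $f^1+g$ is always a line measure.

Let $f^R$ be the image of $\mu_0\,ds\,d\xi$ under $(s,\xi)\mapsto\gamma(s)+\xi$. The ribbon has heights at least one, and $Q$ has diameter at most one. So $\mu_0|Q|$ and the Newtonian potential of $f^0$ are bounded by $C\sup Gf^0$. Chords and arcs of $\gamma$ are comparable uniformly in $R$. Hence $\|Gf^R\|\leqslant C\varepsilon_0^2$, with an absolute constant $C$. Also $Gf^R\to Gf^0$ locally uniformly as $R\to\infty$.

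Consequently there is $\tau>0$ such that, for all large $R$,
\[
\mathcal W_R=\big\{w\in X:\|w-G(f^1+f^R)\|\leqslant\tau\big\}\subset\mathcal W,
\]
and $Gf^R\geqslant2\tau$ within distance $1/2$ of $\supp f^R$. For $w\in\mathcal W_R$, the function $v$ of Lemma \ref{lemS} is uniformly bounded. It satisfies $v\geqslant Gf^R-\tau\geqslant\tau$ on that neighbourhood.

Put $q=4\pi m\lambda^{1-a}$ and $N=\lfloor(\mu_0|Q|/q)^{1/2}\rfloor$. Divide $Q$ into an $N\times N$ grid of equal rectangles, and let $\xi$ run over their centres. To each $\xi$ we attach an element of $\mathcal A\times\mathcal Z$. This gives a curve $\Gamma_\xi$, a map $\Psi_\xi$, a tube $\Psi_\xi(D)$ and a measure $f_\xi$. The centres are at mutual distances at least $\sqrt q/C$. Since $a>1/2$, we have $\ell=o(\sqrt q)$. By \eqref{close}, the tubes are embedded and disjoint, and they lie in the slab $\{x_4\in I\}$.

\smallskip\noindent\textbf{Step 2. The new lines}. In this step the constants do not depend on $R$.

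Each line of $f_\xi$ passes within $C\lambda$ of a point $\Gamma_\xi(t)$ with $|\lambda t|\geqslant R$. Its direction, $n_1(t)$ or $n_2(t)$, has components of size at least $1/3$ along both $e_3$ and $\mathbf n$. The tubes and $B_\rho$ lie in $\{|x_3|\leqslant C\}$. So the line can meet them only at a distance $s\leqslant C$ from $\Gamma_\xi(t)$. For large $R$, this excludes $B_\rho$. At such a distance $s$, the line is at least $s/4-\ell$ away from the cylinder $\gamma\times\R^2$. Hence it meets no other tube, and it meets its own tube only where $|y|\leqslant4K$.

We next use the twisting of the frame. Project to the horizontal space $\R^3$. For $i=1,2$ and $|\lambda t|\geqslant R$, the choice of $\alpha$ and \eqref{close} give
\[
|\det(\Gamma_\xi',n_i,n_i')|\geqslant\frac{\lambda^2}{CR},\qquad|n_i'|\leqslant\frac{C\lambda}R .
\]
Apply the formula for the distance between skew lines. The lines $\Gamma_\xi+\R n_i$ at parameters $t$ and $t'$ are at least $\lambda|t-t'|/C$ apart, provided that $\lambda|t-t'|\leqslant R/C$. Thus the parameters of the lines that meet a given ball of radius $r$ form a set of measure at most $C(1+r/\lambda)$.

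By \eqref{sheet}, the lines carry weight at most $Cq\lambda R^{-1}dt$. For each $t$, this weight is spread with bounded relative density over a disc of radius $C\lambda$. It follows that
\[
f_\xi(B_r(x))\leqslant CqR^{-1}r^2\min(1,r/\lambda),\qquad|f_\xi|_*\leqslant Cq .
\]
Since also $n_i'\ne0$, each $f_\xi$ is a diffuse line measure.

The heights in $\supp f_\xi$ are within $\ell$ of that of $\xi$. So a ball of radius $r\leqslant1$ meets at most $C(r+\sqrt q)/q$ of these supports. Integrating over the radii, we obtain
\begin{equation}\label{small}
\sup G\Big(\sum_\xi f_\xi\Big)\leqslant\frac CR\big(\log R+\sqrt q\,|\log\lambda|\big),\qquad\Big|\sum_\xi f_\xi\Big|_*\leqslant C .
\end{equation}
By \eqref{interp}, $\|G\sum f_\xi\|$ is as small as we wish when $R$ is large and $\lambda$ is small. We now fix $R$.

\smallskip\noindent\textbf{Step 3. The global map}. We identify functions on $D$ with functions on the corresponding tube. Put
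\[
u_\xi=\sigma^{-a}(W+\phi_\xi+\psi_\xi),\qquad g_\xi=\sigma^{-a-2}J^{-1}g_\xi^* .
\]
The sum of the $g_\xi$ has $C^3$ norm less than $\lambda$. It is supported in a set $E_*\Subset\{x_1>\rho,\ x_4\in I\}$ that does not depend on $\lambda$. Let $F$ be given by Lemma \ref{lemR} for $E_*$. Then
\[
f^2=\lambda F+\sum_\xi g_\xi+\sum_\xi f_\xi
\]
satisfies (ii) of Proposition \ref{key}.

Let $S$ be the convolution with a radial non-negative mollifier of radius $10^{-5}\ell$. Given $w\in\mathcal W_R$, let $(v,g)$ come from Lemma \ref{lemS}, and put
\[
v_*=v-\lambda GF,\qquad\tilde v=Sv_*+\lambda GF .
\]
Then \eqref{vt} holds, uniformly in $w$ and $\xi$. On the tube of $\xi$, with derivatives taken in $x$, define
\begin{align*}
\omega_\xi&=2\nabla\chi_K\cdot\nabla u_\xi+u_\xi\Delta\chi_K,\\
e_\xi&=\one_{\{|y|>K/8\}}\big[(v+\chi_Ku_\xi)^p-\chi_K(u_\xi+\tilde v+\sigma^{-a}z_\xi)^p\big]-v^p .
\end{align*}
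Extend both by zero. We now update all the unknowns simultaneously.
\begin{itemize}
\item Each element of $\mathcal A$ is updated by Proposition \ref{inner}.
\item Each $z_\xi$ is replaced by the point of $\mathcal Z$ nearest in $L^2$ to $\sigma^a\chi_{K/8}(v-\tilde v)$.
\item The function $w$ is replaced by
\[
w'=G\Big(f^1+\lambda F+\sum_\xi\big[(1-\chi_K)f_\xi+\omega_\xi+e_\xi\big]\Big).
\]
\end{itemize}

Let us check that $w'\in\mathcal W_R$. The terms $(1-\chi_K)f_\xi$ are handled by \eqref{small}. The function $\sum e_\xi$ is uniformly bounded, because $u_\xi\leqslant C\lambda^{-a}/K$ where $|y|>K/8$. It is supported in a fixed compact set, on a volume $O(\ell^3/q)=o(1)$. So its potential tends to zero in $X$.

The function $\omega_\xi$ is supported where $K\leqslant|y|\leqslant2K$. By \eqref{decay}, the part that comes from $W$ has density $O(q\ell^{-3})$. Its mass per unit length is $q(1+o(1))$, since
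\[
\int_{\R^3}\big(2\nabla\chi_K\cdot\nabla|y|^{-1}+|y|^{-1}\Delta\chi_K\big)dy=4\pi .
\]
By \eqref{phib}, the other part has density at most $C\lambda^{0.99-a}/(\ell\lambda d)$. Its total variation per unit length is $O(\lambda^{0.99-a}\ell)=o(q)$. Thus $\sum\omega_\xi\to f^R$ weakly.

The same bounds, with $q\leqslant\ell^{3/2}$, show that $\sum|\omega_\xi|$ has mass at most $Cr^{5/2}$ in balls of radius $r\leqslant1$. Hence the potentials converge uniformly, and by \eqref{interp} they converge in $X$. All these limits are uniform in the unknowns. Therefore $w'\in\mathcal W_R$ for small $\lambda$.

Fix such a $\lambda$. The functions $w'-G(f^1+\lambda F)$ are equicontinuous. They tend to zero at infinity uniformly, because the directions $n_i$ turn at a rate that is bounded below. Their sources are bounded in $|\cdot|_*$. By \eqref{interp}, $w'$ ranges in a compact subset of $X$ and depends continuously on the unknowns. Schauder's theorem gives a fixed point of the whole map.

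\smallskip\noindent\textbf{Step 4. Conclusion}. We claim that, at the fixed point,
\begin{equation}\label{zeq}
z_\xi=\sigma^a\chi_{K/8}(v-\tilde v).
\end{equation}
In the part $|y|<K$ of a tube, we have $-\Delta v_*=v^p+e_\xi$ and $v-\tilde v=v_*-Sv_*$. Hence
\[
|\Delta v_*|\leqslant C\big(|v_*-Sv_*|+\lambda^{1000-a}\big)\quad\text{for }|y|<K .
\]
On the other hand, the mean value formula gives
\[
|v_*-Sv_*|(x)+\ell\,|\nabla(v_*-Sv_*)|(x)\leqslant C\ell^2\sup_{B(x,10^{-5}\ell)}|\Delta v_*| .
\]
Use these two inequalities alternately, $2000$ times, on shrinking tubes. As $\ell^2=\lambda^{1/2}$, we get $|\Delta v_*|\leqslant C\lambda^{1000-a}$ for $|y|\leqslant K/2$. The right side of \eqref{zeq} therefore has $C^1$ norm at most $C\ell^2\lambda^{1000}$ in the variables $(y,t)$. So it belongs to $\mathcal Z$, and \eqref{zeq} follows.

Now put $u'=v+\sum_\xi\chi_Ku_\xi$. By \eqref{inn},
\[
-\Delta(\chi_Ku_\xi)=\chi_K(u_\xi+\tilde v+\sigma^{-a}z_\xi)^p+\chi_Kf_\xi+g_\xi-\omega_\xi .
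\]
Add these equations to that of $v$. Where $|y|\leqslant K/8$ we use \eqref{zeq}, and elsewhere the definition of $e_\xi$. Since $\chi_Ku_\xi$ has compact support, we obtain
\[
u'=G\big((u')_+^p+f^1+g+f^2\big).
\]
We have $\|Gf^1\|\leqslant\|G(f^0+f^1)\|<\varepsilon_0^2$, while $\|Gg\|$ and $\|Gf^2\|$ are as small as we wish. Also $u'=v$ outside the tubes, which form a bounded set. Thus $(u',f^1+g+f^2)$ is a state.

Finally, inside $B_\rho$ the tubes lie within $C\ell$ of $\supp f^0$. Properties (i) and (iii) therefore follow from Lemma \ref{lemS}. This proves Proposition \ref{key}, and with it Theorem \ref{thm}. \qed

\begin{thebibliography}{dPKW07}

\bibitem[BE91]{BE91} G. Bianchi and H. Egnell, A note on the Sobolev inequality, \textit{J. Funct. Anal.} 100 (1991), 18--24.

\bibitem[CLZ14]{CLZ14} Z. Chen, C.-S. Lin and W. Zou, Monotonicity and nonexistence results to cooperative systems in the half space, \textit{J. Funct. Anal.} 266 (2014), 1088--1105.

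\bibitem[CHZ26]{CHZ26} Z. Cheng, L.-H. Huang and W. Zou, Nonexistence of positive solutions stable outside a compact set for the Lane--Emden system in a half-space, arXiv:2611.10421.

\bibitem[Dan92]{Dan92} E. N. Dancer, Some notes on the method of moving planes, \textit{Bull. Austral. Math. Soc.} 46 (1992), 425--434.

\bibitem[Dan01]{Dan01} E. N. Dancer, New solutions of equations on $\R^n$, \textit{Ann. Scuola Norm. Sup. Pisa} 30 (2001), 535--563.

\bibitem[dPKW07]{dPKW07} M. del Pino, M. Kowalczyk and J. Wei, Concentration on curves for nonlinear Schr\"odinger equations, \textit{Comm. Pure Appl. Math.} 60 (2007), 113--146.

\bibitem[dPMP10]{dPMP10} M. del Pino, M. Musso and F. Pacard, Bubbling along boundary geodesics near the second critical exponent, \textit{J. Eur. Math. Soc.} 12 (2010), 1553--1605.

\bibitem[DFP22]{DFP22} L. Dupaigne, A. Farina and T. Petitt, Liouville-type theorems for the Lane--Emden equation in the half-space and cones, arXiv:2207.06049.

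\bibitem[DSS22]{DSS22} L. Dupaigne, B. Sirakov and Ph. Souplet, A Liouville-type theorem for the Lane--Emden equation in a half-space, \textit{Int. Math. Res. Not.} (2022); arXiv:2003.11466.

\bibitem[Far07]{Far07} A. Farina, On the classification of solutions of the Lane--Emden equation on unbounded domains of $\R^N$, \textit{J. Math. Pures Appl.} 87 (2007), 537--561.

\bibitem[GS81]{GS81} B. Gidas and J. Spruck, A priori bounds for positive solutions of nonlinear elliptic equations, \textit{Comm. Partial Differential Equations} 6 (1981), 883--901.

\bibitem[Hel99]{Hel99} S. Helgason, \textit{The Radon Transform}, 2nd ed., Birkh\"auser, 1999.

\bibitem[JK85]{JK85} D. Jerison and C. E. Kenig, Unique continuation and absence of positive eigenvalues for Schr\"odinger operators, \textit{Ann. of Math.} 121 (1985), 463--494.

\bibitem[LS26]{LS26} Y. Li and Ph. Souplet, Liouville theorem for monotone solutions of the Lane--Emden system in a half-space, arXiv:2611.02113.

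\bibitem[MM02]{MM02} A. Malchiodi and M. Montenegro, Boundary concentration phenomena for a singularly perturbed elliptic problem, \textit{Comm. Pure Appl. Math.} 55 (2002), 1507--1568.

\bibitem[Mou81]{Mou81} E. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators, \textit{Comm. Math. Phys.} 78 (1981), 391--408.

\bibitem[SV25]{SV25} B. Sciunzi and D. Vuono, Monotonicity and Liouville-type theorems for semilinear elliptic problems in the half space, arXiv:2510.01865.

\bibitem[SS20]{SS20} B. Sirakov and Ph. Souplet, Liouville-type theorems for unbounded solutions of elliptic equations in half-spaces, arXiv:2002.07247.

\end{thebibliography}

\end{document}
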